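\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\calK}{\mathcal K}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}

\title{Curves on the generic abelian variety: factorial size or many components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Complete intersections give curves of genus and degree $g^{g+o(g)}$ on every principally polarized abelian variety of dimension $g$. We study whether the generic abelian variety contains much smaller curves. We degenerate it one dimension at a time, and count the components of the limit curve that survive in the abelian part. If there are $o(g)$ of them, then the genus and the degree are at least $g^{g-o(g)}$. If there are polynomially many, then both are at least $g^{cg}$ for some $c>0$. The proof is tropical. Deleting these components cuts the dual graph into pieces that carry integer masses, and in the $j$-th step of the degeneration the pieces of positive mass are forced to merge about $j$ at a time. We do not obtain a factorial bound for all curves.
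\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Jacobians and Prym varieties allow one to study abelian varieties by means of curves. The general principally polarized abelian variety (ppav) of dimension $g$ is a Jacobian for $g\leq3$ and a Prym variety for $g\leq5$. For $g=6$ it is a Prym--Tyurin variety of exponent $6$, by~\cite{ADFIO}. The bigonal, trigonal and tetragonal constructions, whose tropical theory was begun by R\"ohrle and Zakharov~\cite{RZ}, relate different presentations of this kind. No comparable presentation is known in higher dimension, and one would like to know how large the curve has to be.

Let $\KK$ be an algebraic closure of the function field of $\mathcal A_g$ over $\CC$, where $g\geq2$, and let $(A,\theta)$ be the generic ppav over $\KK$. A \emph{curve on $A$} is a smooth connected projective curve $C$ together with a nonconstant morphism $f:C\to A$. Its invariants are its genus $h$ and its \emph{degree} $m$, the positive integer defined by
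\[
f_*[C]=m\,\frac{\theta^{g-1}}{(g-1)!}.
\]
Any curve on a very general complex ppav spreads out to a curve on $A$ with the same invariants. Intersecting $g-1$ general members of $|2\Theta|$ gives $m=2^{g-1}(g-1)!$ and $2h-2=(g-1)2^gg!$, so both invariants can be as small as $g^{g+o(g)}$.

The published lower bounds are far from this. Pirola~\cite{Pirola} proved that $h>g(g-1)/2$ for $g\geq4$. Engel, de Gaay Fortman and Schreieder~\cite{EGFS} proved that $m$ is even for $g\geq4$. Engel and Schreieder~\cite{ES} then showed that every prime $p\leq g/2$ divides $m$, so that $m\geq e^{g/2+o(g)}$. It is natural to ask whether the true growth is factorial.

We prove a factorial bound in terms of the way in which $C$ degenerates. A \emph{flag cusp} is a valuation $\nu$ of $\KK$ at which $A$ degenerates in $g$ successive steps, each step generic and infinitely smaller than the one before (Definition~\ref{def:cusp}). After $r\leq g-1$ steps, the limit of $A$ is an extension of an abelian variety $A_r$ of dimension $g-r$ by a torus, and the limit of $C$ is a stable curve. We denote by $s_r(C,\nu)$ the number of components of this curve whose Jacobians map nontrivially to $A_r$.

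\begin{theorem}\label{thm:main}
Let $C$ be a curve on $A$ of genus $h$ and degree $m$, and let $\nu$ be a flag cusp. Let $N,L,k,r$ be positive integers with $L\geq4N-3$ and $kL\leq r\leq g-1$. Then
\[
s_r(C,\nu)\geq(N+1)^k\qquad\text{or}\qquad\min(h,m)\geq(L-4N+3)!.
\]
\end{theorem}

Choosing the parameters gives the following statements.

\begin{corollary}\label{cor:main}
Let $s=s_{g-1}(C,\nu)$ for some flag cusp $\nu$. Fix a real number $c>0$, and let $o(1)$ refer to $g\to\infty$.
\begin{enumerate}
\item If $4s\leq g+2$, then $\min(h,m)\geq(g-4s+2)!$. In particular, $s=1$ implies $\min(h,m)\geq(g-2)!$, and $s=o(g)$ implies $\min(h,m)\geq g^{(1-o(1))g}$.
\item If $s\leq g^c$, then $\min(h,m)\geq g^{(1/k-o(1))g}$, where $k=\lfloor c\rfloor+1$.
\item If $\min(h,m)\leq e^{cg}$, then $s\geq g^{(1/c-o(1))\log g}$.
\item For every curve on $A$ we have $h\geq g^{(1/2-o(1))\sqrt g}$.
\end{enumerate}
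\end{corollary}

The exponent in (1) matches that of complete intersections, and it is enough for the hypothesis to hold at a single flag cusp. Since $h\geq s$, the genus is also factorial when $s$ is. Hence a sequence of curves of genus $g^{o(g)}$ would have to break, at every flag cusp, into superpolynomially but subfactorially many components.

This falls short of answering the question above, because we cannot exclude the intermediate range. We also do not know whether curves with $s$ polynomial in $g$ exist when $g$ is large. If they do not, then (1) and (2) serve only as constraints on degenerations.

We now describe the proof. The dual graph of the limit of $C$ maps harmonically to a tropical abelian variety in the sense of~\cite{MZ}, with edge lengths in an ordered group of higher rank. After $j$ steps we delete the components that we are counting, and call the remaining connected pieces \emph{webs}. If few components have been deleted, each web has a \emph{mass}, which is a nonnegative integer, and the masses add up to $m$. In the next step the webs merge. A web of positive mass must wind around the new circle of the torus, and in doing so it is displaced by a generic vector of length $j$. Each old web has only one height on the new circle, so it can account for only one of the $j$ independent parameters. Thus about $j$ old webs are needed for each new one, and the product of these factors is the factorial.

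The use of monodromy to turn a curve on $A$ into a graph follows~\cite{EGFS}. There the obstruction is a congruence, whereas ours comes from the positivity of edge lengths. Bounding curves by following the way in which they break is the strategy of Chen, Church and Zhao~\cite{CCZ} for complete intersections. The conservation law in Proposition~\ref{prop:merge} is the tropical Menelaus relation (see~\cite{Mikhalkin}), and webs are bridges of a subgraph in the sense of Tutte.

\subsection*{Directions for future research}
Masses are defined only while the number of deleted components is less than about half the number of steps. Once a component splits into more pieces than that, our argument starts again inside each piece, and the factorials obtained before and after the splitting do not multiply. A factorial bound for all curves would require control of these splittings. It would also be interesting to determine the least possible value of $s_r(C,\nu)$ as $C$ varies.

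\subsection*{Organization of the article}
Sections~\ref{sec:flag} and~\ref{sec:webs} are purely combinatorial and end with Theorem~\ref{thm:tropical}, the tropical version of Theorem~\ref{thm:main}. In Section~\ref{sec:trop} we define flag cusps and tropicalize curves on $A$. We deduce the results stated above in Section~\ref{sec:proof}.

\section{Tropical curves in flag tori}\label{sec:flag}

We write coordinates of vectors as superscripts. We regard $\QQ^j$ as the span of the first $j$ basis vectors of $\QQ^g$, and denote by $x_{\leq j}$ the first $j$ coordinates of $x$. In this section and the next, $g\geq1$ is arbitrary.

\subsection{Flag matrices}
Let $F$ be a totally ordered $\QQ$-vector space. A subspace $F'$ is \emph{convex} if $0\leq x\leq y$ and $y\in F'$ imply $x\in F'$. We will often use the following consequence: if a sum of nonnegative elements lies in $F'$, then so does each term. Fix a chain of convex subspaces $F=F_1\supseteq F_2\supseteq\dots\supseteq F_{g+1}$.

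\begin{definition}
A \emph{flag matrix} is a symmetric $g\times g$ matrix $Q$ over $F$ such that, for each $b$, the entries $Q_{1b},\dots,Q_{bb}$ lie in $F_b$ and are linearly independent modulo $F_{b+1}$, and $Q_{bb}>0$.
\end{definition}

Write $Q(\xi,\eta)=\xi^TQ\eta$. If the first nonzero coordinate of $\xi\in\QQ^g$ is $\xi^i$, then $Q(\xi,\xi)\equiv(\xi^i)^2Q_{ii}$ modulo $F_{i+1}$. Hence
\begin{equation}\label{eq:positive}
Q(\xi,\xi)>0\ \text{ for }\xi\neq0,\qquad\text{and}\qquad Q(\xi,\xi)\in F_{j+1}\iff\xi_{\leq j}=0.
\end{equation}
We think of $Q$ as the period matrix of the tropical ppav $F^g/Q\ZZ^g$.

\begin{lemma}\label{lem:scalar}
Let $V\subseteq\QQ^j$ be a subspace with $\dim V\geq2$ or $V=\QQ^j$. Let $B:V\to\QQ^j$ be a linear map such that $Q(B\xi,\eta)\equiv Q(B\eta,\xi)$ modulo $F_{j+1}$ for all $\xi,\eta\in V$. Then $B$ is multiplication by a rational number.
\end{lemma}

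\begin{proof}
The case $j=1$ is trivial, so assume that $\dim V\geq2$. The entries $Q_{ab}$ with $a\leq b\leq j$ are independent modulo $F_{j+1}$. Therefore $(B\xi)\cdot\eta=(B\eta)\cdot\xi$ in the symmetric algebra of $\QQ^j$. For independent $\xi$ and $\eta$, unique factorization gives $B\xi=c\xi$ and $B\eta=c\eta$ with the same $c$.
\end{proof}

\subsection{Tropical curves}
An oriented edge $e$ of a graph has a tail $e^-$, a head $e^+$ and a reverse $\bar e$.

\begin{definition}\label{def:curve}
A \emph{tropical curve over $Q$} is a finite connected graph $\Ga$ with lengths $\ell(e)\in F_{>0}$ and slopes $\ga(e)=-\ga(\bar e)\in\ZZ^g$ satisfying the following conditions.
\begin{enumerate}
\item The slopes of the edges leaving any vertex add up to zero.
\item For every cycle $c\in H_1(\Ga,\ZZ)$ there is a vector $\la(c)\in\ZZ^g$ with $\sum_ec(e)\ell(e)\ga(e)=Q\la(c)$.
\end{enumerate}
\end{definition}

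The vector $\la(c)$ is unique by~\eqref{eq:positive}. The \emph{energy} of a set $S$ of edges is the symmetric form
\[
E_S(\xi,\eta)=\sum_{e\in S}\ell(e)\langle\xi,\ga(e)\rangle\langle\eta,\ga(e)\rangle.
\]
For $\xi\in\ZZ^g$, the chain $c_\xi=\sum\langle\xi,\ga(e)\rangle e$ is a cycle by (1), and $E_\Ga(\xi,\eta)=Q(\la(c_\xi),\eta)$. Lemma~\ref{lem:scalar} then shows that $E_\Ga=mQ$ for an integer $m\geq0$, the \emph{degree} of $\Ga$. We always assume that $m>0$. The \emph{genus} of $\Ga$ is $b_1(\Ga)$.

\subsection{Clusters and sites}
Let $0\leq j\leq g-1$. Keep all vertices of $\Ga$, and keep the edges whose length lies in $F_{j+1}$. The connected components of this subgraph are the \emph{clusters of level $j$}. An edge is \emph{heavy} if $\ga^g(e)\neq0$. Heavy edges exist because $m>0$. A \emph{site of level $j$} is a cluster of level $j$ that contains a heavy edge.

\begin{lemma}\label{lem:basic}
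Let $0\leq j\leq g-1$.
\begin{enumerate}
\item If $\ga^a(e)\neq0$, then $\ell(e)\in F_a$.
\item A cycle $c$ contained in a cluster of level $j$ has $\la(c)_{\leq j}=0$.
\item A cycle $c$ that contains no heavy edge has $\la(c)=0$.
\item An edge that is not contained in a site of level $j$ has slope in $\ZZ^j$.
\item A site $P$ of level $j$, with the slopes $(\ga^{j+1},\dots,\ga^g)$, is a tropical curve over the flag matrix $(Q_{ab})_{a,b>j}$. Its degree lies between $1$ and $m$. Its sites of level $i$ are the sites of $\Ga$ of level $j+i$ contained in $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from $\sum\ell(e)\ga^a(e)^2=mQ_{aa}\in F_a$. In (2), the vector $Q\la(c)$ has entries in $F_{j+1}$, so~\eqref{eq:positive} applies. In (3), the last entry of $Q\la(c)$ vanishes, and the last row of $Q$ has independent entries.

For (4), suppose that $\ga^a(e)\neq0$ with $a>j$. By (1), the edge $e$ lies in a cluster $P$ of level $j$, and $c=\sum_{e'\in P}\ga^a(e')e'$ is a cycle. The $a$-th entry of $Q\la(c)$ is $\sum_{e'\in P}\ell(e')\ga^a(e')^2>0$. So $P$ contains a heavy edge by (3).

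In (5) we use the chain $F_{j+1}\supseteq\dots\supseteq F_{g+1}$. The two conditions of Definition~\ref{def:curve} follow from (1) and (2). The degree $m_P$ satisfies $m_PQ_{gg}=\sum_{e\in P}\ell(e)\ga^g(e)^2$, so $0<m_P\leq m$. The last assertion is clear.
\end{proof}

By (1), every heavy edge lies in a site of every level. Hence each site of level $j+1$ lies in a site of level $j$, and each site of level $j\leq g-2$ contains a site of level $j+1$. In particular, the number of sites is nondecreasing in $j$.

We fix two normalizations. First, we subdivide every edge at its midpoint. This does not change the genus, the degree or the number of sites. Afterwards, an edge whose endpoints both lie in sites of level $j$ is contained in one such site.

Second, we choose a spanning tree of $\Ga$ that meets every cluster of every level in a connected subgraph. This is possible because the clusters are nested. We root the tree at an endpoint of a heavy edge. Let $p(x)\in F^g$ be the sum of $\ell(e)\ga(e)$ along the path in the tree from the root to the vertex $x$, and let $\la(e)$ be the value of $\la$ on the fundamental cycle of $e$. Then
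\[
\ell(e)\ga(e)=p(e^+)-p(e^-)+Q\la(e).
\]
By Lemma~\ref{lem:basic}, we have $p^a(x)\in F_a$ for all $a$ and $x$. Moreover,
\begin{equation}\label{eq:gauge}
\text{on a cluster of level $j$, the function $p$ is constant modulo $F_{j+1}$, and $\la(e)_{\leq j}=0$.}
\end{equation}

\section{Webs and their masses}\label{sec:webs}

\subsection{Webs}
Let $1\leq j\leq g-1$. A \emph{web of level $j$} is a connected component $K$ of the graph obtained from $\Ga$ by deleting the vertices of all sites of level $j$. A \emph{leg} of $K$ is an oriented edge with tail in $K$ and head in a site. The length of a leg does not lie in $F_{j+1}$. The edges and legs of $K$ have slopes in $\ZZ^j$ by Lemma~\ref{lem:basic}(4), and the slopes of the legs add up to zero.

By Lemma~\ref{lem:basic}(3), the map $\la$ vanishes on the cycles of $K$. So $K$ has a \emph{lift}, that is, a function $\mu$ from its vertices to $\ZZ^g$ with $\mu(e^+)=\mu(e^-)+\la(e)$ for each edge $e$ of $K$. For a vertex $x$ and a leg $e$ of $K$, we put
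\[
z(x)=p(x)+Q\mu(x),\qquad\mu(e)=\mu(e^-)+\la(e),\qquad z(e)=p(e^+)+Q\mu(e).
\]
We think of $z(e)$ as the position of the head of $e$. Then $z$ increases by $\ell(e)\ga(e)$ along every edge or leg $e$.

Let $\calK$ be a set of webs of level $j$. Denote by $E_\calK$ the energy of all their edges and legs. For a site $w$, let $J_w$ be the sum of the slopes of the legs of $\calK$ that end in $w$. Define
\[
U(\calK)=\operatorname{span}\{J_w\}\subseteq\QQ^j,\qquad M(\calK)=\sum_{\text{legs }e}\ga(e)\,\mu(e)_{\leq j}^T\in\ZZ^{j\times j}.
\]
The matrix $M(\calK)$ does not depend on the lifts. Since $\sum_wJ_w=0$, we have $\dim U(\calK)\leq N-1$ if there are at most $N$ sites. We denote by $U(\calK)^\perp$ the orthogonal complement in $\QQ^j$.

\begin{proposition}\label{prop:mass}
Suppose that there are at most $N$ sites of level $j$, and that $j\geq2N-1$. For every set $\calK$ of webs of level $j$ there is a unique integer $m(\calK)\geq0$, the \emph{mass} of $\calK$, such that all $\xi\in U(\calK)^\perp$ satisfy
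\begin{equation}\label{eq:mass}
M(\calK)^T\xi=m(\calK)\xi,\qquad E_\calK(\xi,\xi)\equiv m(\calK)Q(\xi,\xi)\pmod{F_{j+1}}.
\end{equation}
The mass has the following properties.
\begin{enumerate}
\item It is additive on disjoint sets of webs, and the set of all webs has mass $m$.
\item If $m(\calK)=0$, then the slopes of all legs of $\calK$ lie in $U(\calK)$.
\item A web of positive mass has at least $j-N+2$ legs.
\end{enumerate}
\end{proposition}

\begin{proof}
Summation by parts and the balancing condition give
\[
E_\calK(\xi,\eta)=\sum_{\text{legs }e}\langle\xi,\ga(e)\rangle\langle\eta,z(e)\rangle.
\]
By~\eqref{eq:gauge}, a leg ending in $w$ has $z(e)\equiv p_w+Q\mu(e)_{\leq j}$ modulo $F_{j+1}$, where $p_w$ depends only on $w$. For $\xi\in U(\calK)^\perp$ the terms $p_w$ cancel, and so
\[
E_\calK(\xi,\eta)\equiv Q\big(M(\calK)^T\xi,\eta\big)\pmod{F_{j+1}}.
\]
The left side is symmetric. The space $U(\calK)^\perp$ is all of $\QQ^j$ if $N=1$, and has dimension at least $j-N+1\geq2$ otherwise. So Lemma~\ref{lem:scalar} gives a rational number $m(\calK)$ satisfying~\eqref{eq:mass}. It is an integer because it is an eigenvalue of an integer matrix. It is nonnegative by~\eqref{eq:positive}, because $E_\calK(\xi,\xi)\geq0$.

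Let $\calK$ and $\calK'$ be disjoint. Since $j>2(N-1)$, there is a nonzero $\xi\in\QQ^j$ orthogonal to both $U(\calK)$ and $U(\calK')$, and hence also to $U(\calK\cup\calK')$. As $M$ is additive, so is the mass. For the set of all webs, $E_\calK\equiv E_\Ga=mQ$ modulo $F_{j+1}$. This proves (1).

If $m(\calK)=0$ and $\xi\in U(\calK)^\perp$, then $\ell(e)\langle\xi,\ga(e)\rangle^2\in F_{j+1}$ for every leg $e$. Since $\ell(e)\notin F_{j+1}$, we get $\langle\xi,\ga(e)\rangle=0$. This proves (2).

Finally, if $m(K)>0$, then by~\eqref{eq:mass} no nonzero $\xi\in U(K)^\perp$ is orthogonal to the slopes of all legs of $K$. These slopes therefore span a space of dimension at least $j-N+1$. They add up to zero, and (3) follows.
\end{proof}

\subsection{Merging}
Each web of level $j$ lies in a unique web of level $j+1$. The next proposition is the main step of the proof.

\begin{proposition}\label{prop:merge}
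Let $2N-1\leq j\leq g-2$, and suppose that there are at most $N$ sites of level $j+1$. Then a web $K^+$ of level $j+1$ and of positive mass contains at least $j-4(N-1)$ webs of level $j$ and of positive mass.
\end{proposition}

\begin{proof}
We call the sites of level $j$ \emph{old} and those of level $j+1$ \emph{new}. There are at most $N$ of each. Let $\calK$ be the set of webs of level $j$ contained in $K^+$. Choose a lift of $K^+$, and give the webs of $\calK$ the induced lifts.

\medskip
\textbf{The mass is preserved.}
The edges and legs of $K^+$ are those of $\calK$, together with some edges inside old sites. Hence $E_{K^+}\equiv E_\calK$ modulo $F_{j+1}$. Choose a nonzero $\xi\in\QQ^j$ orthogonal to $U(\calK)$ and $U(K^+)$. Applying~\eqref{eq:mass} at both levels and using~\eqref{eq:positive}, we find that $m(\calK)=m(K^+)>0$.

\medskip
\textbf{Heights.}
Put $u=j+1$ and $G=F_{j+1}/F_{j+2}$, and consider the classes
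\[
\beta=(Q_{1u},\dots,Q_{ju})\in G^j,\qquad\ep=Q_{uu}\in G.
\]
The elements $\beta^1,\dots,\beta^j,\ep$ are linearly independent. For $\mu\in\ZZ^g$ we have, modulo $F_{j+2}$,
\begin{equation}\label{eq:periods}
(Q\mu)^u\equiv\langle\beta,\mu_{\leq j}\rangle+\mu^u\ep,\qquad\text{and}\qquad(Q\mu)_{\leq j}\equiv\mu^u\beta\ \text{ if }\mu_{\leq j}=0.
\end{equation}

The coordinate $z^u$ takes values in $F_{j+1}$. It is constant on each $K\in\calK$ and on its legs, because their slopes lie in $\ZZ^j$. Let $h_K\in G$ be its class, the \emph{height} of $K$. For a leg $e$ of $K$ put $\hat h(e)=h_K-\langle\beta,\mu(e)_{\leq j}\rangle$, and define
\[
T=\sum_{\text{legs }e\text{ of }\calK}\hat h(e)\,\ga(e)\in G^j.
\]
The slopes of the legs of each web add up to zero, so $T=-M(\calK)\beta$. By~\eqref{eq:mass},
\begin{equation}\label{eq:torque}
\langle\xi,T\rangle=-m(\calK)\langle\xi,\beta\rangle\qquad\text{for all }\xi\in U(\calK)^\perp.
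\end{equation}

By~\eqref{eq:gauge}, the function $p$ is constant modulo $F_{j+2}$ on each new site $v$. Let $H_v\in G$ be the class of $p^u$ there, and let $y_v\in(F/F_{j+2})^j$ be the class of $p_{\leq j}$. If $v$ and $v'$ lie in the same old site, then $y_v-y_{v'}\in G^j$. Let $G_0\subseteq G$ be the span of $\ep$ and all the $H_v$. The new site containing the root has $H_v=0$, so $\dim G_0\leq N$. Since $\ep$ is independent of the $\beta^i$, it follows that
\begin{equation}\label{eq:kernel}
\dim\{\xi\in\QQ^j:\langle\xi,\beta\rangle\in G_0\}\leq N-1.
\end{equation}

\medskip
\textbf{A second computation of $T$.}
We now group the legs of $\calK$ according to their heads. If the head of $e$ lies in a new site $v$, then $\hat h(e)=H_v+\mu^u(e)\ep\in G_0$ by~\eqref{eq:periods}.

Every other leg has its head in $K^+$. Consider the subgraph of $K^+$ induced on the vertices that lie in old sites, and call its connected components \emph{pieces}. A piece $I$ lies in a single old site. By~\eqref{eq:gauge}, the function $\mu_{\leq j}$ has a constant value $\mu_I\in\ZZ^j$ on it. Let $T_I$ be the part of the sum $T$ that comes from the legs with head in $I$. Then
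\begin{equation}\label{eq:sum}
T\equiv\sum_IT_I\pmod{G_0^j}.
\end{equation}

We claim that the classes of the $T_I$ in $(G/G_0)^j$ span a space of dimension at most $N$. Fix $I$ and put $\hat z=z-Q\mu_I$. For an oriented edge $e$ with tail in $I$, set
\[
\varphi(e)=\hat z^u\,\ga(e)_{\leq j}-\ga^u(e)\,\hat z_{\leq j}\in F^j.
\]
This has the same value whether $\hat z$ is taken at the tail or at the head of $e$, since the two positions differ by $\ell(e)\ga(e)$. In particular $\varphi(\bar e)=-\varphi(e)$ for the edges of $I$. By balancing, the values of $\varphi$ on the edges leaving a vertex add up to zero. Hence so do its values on the edges leaving $I$.

These edges are of two kinds. The first kind are the reverses of legs of $\calK$. They have $\ga^u=0$, and modulo $F_{j+2}$ they contribute $-T_I$ in total. The second kind are legs $e$ of $K^+$, which run inside the old site to some new site $v(e)$. For these we have $\mu(e)_{\leq j}=\mu_I$. Evaluating $\varphi$ at their heads by means of~\eqref{eq:periods}, we obtain
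\[
T_I=\sum_e\Big[\big(H_{v(e)}+\mu^u(e)\ep\big)\ga(e)_{\leq j}-\ga^u(e)\big(y_{v(e)}+\mu^u(e)\beta\big)\Big],
\]
where the sum runs over the edges of the second kind. The first term in the bracket lies in $G_0^j$. Also $\sum_e\ga^u(e)=0$ by balancing. So modulo $G_0^j$, the vector $T_I$ is a linear combination of $\beta$ and of differences $y_v-y_{v'}$, with $v$ and $v'$ in the same old site. All these differences together span a space of dimension at most $N-1$. This proves the claim.

By the claim and~\eqref{eq:sum}, there are pieces $I_1,\dots,I_n$ with $n\leq N$ and rational numbers $c_1,\dots,c_n$ such that
\begin{equation}\label{eq:few}
T\equiv c_1T_{I_1}+\dots+c_nT_{I_n}\pmod{G_0^j}.
\end{equation}

\medskip
\textbf{Comparison of ranks.}
Let $\calK_0$ be the set of webs of mass zero in $\calK$, and let $W$ be the number of the remaining webs in $\calK$. By Proposition~\ref{prop:mass}, the set $\calK_0$ has mass zero, so the slopes of its legs lie in $U(\calK_0)$. Let $\Xi=U(\calK)^\perp\cap U(\calK_0)^\perp$, so that $\dim\Xi\geq j-2(N-1)$. Consider the linear map
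\[
\Xi\longrightarrow G/G_0,\qquad\xi\longmapsto\langle\xi,T\rangle.
\]
Since $m(\calK)>0$, its rank is at least $j-3(N-1)$ by~\eqref{eq:torque} and~\eqref{eq:kernel}.

On the other hand, the legs of $\calK_0$ do not contribute to $\langle\xi,T_I\rangle$. By~\eqref{eq:few}, the image of the map therefore lies in the span of the elements $h_K-\langle\beta,\mu_{I_q}\rangle$, where $K\in\calK\setminus\calK_0$ and $1\leq q\leq n$. This span is zero if $n=0$. Otherwise it lies in the span of the $W$ elements with $q=1$ and the $n-1$ elements $\langle\beta,\mu_{I_q}-\mu_{I_1}\rangle$ with $q>1$. In both cases the rank is at most $W+N-1$. Hence $W\geq j-4(N-1)$.
\end{proof}

\subsection{The tropical theorem}

\begin{theorem}\label{thm:tropical}
Let $\Ga$ be a tropical curve of degree $m>0$ over a $g\times g$ flag matrix. Let $N,L,k$ be positive integers with $L\geq4N-3$ and $kL\leq g-1$. If $\Ga$ has fewer than $(N+1)^k$ sites of level $kL$, then
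\[
\min\big(b_1(\Ga),m\big)\geq(L-4N+3)!.
\]
\end{theorem}

\begin{proof}
First let $k=1$, so that there are at most $N$ sites of each level $j\leq L$. Put $j_0=4N-3\geq2N-1$. For $j_0\leq j\leq L$, let $W_j$ be the number of webs of level $j$ and of positive mass. The masses are nonnegative integers with sum $m$, so $1\leq W_j\leq m$. Proposition~\ref{prop:merge} gives $W_j\geq(j-4N+4)W_{j+1}$ for $j<L$. Therefore
\[
m\geq W_{j_0}\geq(L-4N+3)!.
\]

To bound the genus, contract each web and each site of level $j_0$ to a point. This does not increase $b_1$, and it leaves a connected bipartite graph whose edges are the legs. Every web has a leg, and a web of positive mass has at least $3N-1$ legs by Proposition~\ref{prop:mass}(3). Hence
\[
b_1(\Ga)\geq(3N-2)W_{j_0}-(N-1)\geq W_{j_0}.
\]

Now let $k$ be arbitrary. For some $0\leq i<k$, some site $P$ of level $iL$ contains at most $N$ sites of level $(i+1)L$. Otherwise there would be at least $(N+1)^k$ sites of level $kL$. By Lemma~\ref{lem:basic}(5), $P$ is a tropical curve over a flag matrix of size $g-iL\geq L+1$. It has at most $N$ sites of level $L$, and its genus and degree are at most those of $\Ga$. The first case applied to $P$ completes the proof.
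\end{proof}

\section{Tropicalization at a flag cusp}\label{sec:trop}

\subsection{Flag cusps}
Fix a smooth projective toroidal compactification $\overline{\mathcal A}$ of the moduli space of ppavs with level $3$ structure, whose boundary has normal crossings. The universal family extends to a semiabelian scheme over it~\cite[Chapters IV and V]{FC}. We embed its function field in $\KK$.

Let $o$ be a zero-dimensional boundary stratum, and let $t_1,\dots,t_d$ be local equations of the boundary divisors through $o$, where $d=g(g+1)/2$. The first homology of a nearby abelian variety has a basis $a_1,\dots,a_g,b_1,\dots,b_g$ in which the $a_i$ span the lattice of vanishing cycles, and $\langle b_i,a_j\rangle=\delta_{ij}$. The monodromy around $t_k=0$ is
\[
\alpha\longmapsto\alpha+\sum_{i,j}(\sigma_k)_{ij}\langle\alpha,a_i\rangle a_j.
\]
Here $\sigma_1,\dots,\sigma_d$ are positive semidefinite integer matrices that generate a maximal cone of the fan. We use the same sign convention for the polarization as for intersection forms on curves.

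\begin{definition}\label{def:cusp}
A \emph{flag cusp} is a valuation $\nu$ of $\KK$, trivial on $\CC$ and centered at such a point $o$, with the following property. For some basis as above and some chain of convex subspaces $F=F_1\supseteq\dots\supseteq F_{g+1}=0$ of the value group, $Q=\sum_k\nu(t_k)\sigma_k$ is a flag matrix.
\end{definition}

The value group of a flag cusp has rational rank $d$, so its residue field is $\CC$ by Abhyankar's inequality.

\begin{lemma}\label{lem:exist}
Flag cusps exist.
\end{lemma}

\begin{proof}
Let $F$ have a basis of positive elements $x_{ij}$, for $0\leq i<j\leq g$. Order it lexicographically, in such a way that $x_{ij}$ is infinitely larger than $x_{i'j'}$ whenever $j<j'$. Let $F_b$ be the span of the $x_{ij}$ with $j\geq b$. Let $e_1,\dots,e_g$ be the standard basis of $\ZZ^g$, put $e_0=0$, and set
\[
Q=\sum_{i<j}x_{ij}(e_j-e_i)(e_j-e_i)^T.
\]
Then $Q_{ab}=-x_{ab}$ for $a<b$, and $Q_{bb}\equiv\sum_{i<b}x_{ib}$ modulo $F_{b+1}$. So $Q$ is a flag matrix.

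The rational polyhedral cone spanned by the matrices $(e_j-e_i)(e_j-e_i)^T$ is covered by finitely many cones of the fan. Hence $Q$ satisfies the linear inequalities that define one of them. The entries $Q_{ab}$ with $a\leq b$ are independent, so this cone is maximal, and $Q=\sum w_k\sigma_k$ with all $w_k\in F_{>0}$. Take the monomial valuation with $\nu(t_k)=w_k$ at the corresponding point $o$, and extend it to $\KK$.
\end{proof}

For $1\leq r\leq g-1$, let $\nu_r$ be the composition of $\nu$ with $F\to F/F_{r+1}$. Let $A_r$ be the abelian part of the reduction of $A$ at $\nu_r$. The abelian part of the reduction of $\operatorname{Jac}(C)$ is the product of the Jacobians of the normalized components of the stable reduction of $C$, and $f$ induces a homomorphism from this product to $A_r$. The number $s_r(C,\nu)$ of the introduction counts the factors on which this homomorphism is nonzero. Each of them has positive dimension, so $s_r(C,\nu)\leq h$.

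\subsection{The tropical curve}

\begin{proposition}\label{prop:trop}
Let $C$ be a curve on $A$ of genus $h$ and degree $m$, and let $\nu$ be a flag cusp with matrix $Q$. There is a tropical curve $\Ga$ over $Q$ of degree $m$ and genus at most $h$. For every $1\leq r\leq g-1$, it has at most $s_r(C,\nu)$ sites of level $r$.
\end{proposition}

\begin{proof}
Since $A$ is simple, $h\geq g\geq2$. By stable reduction and resolution of singularities, there is a smooth projective variety $B$ with function field inside $\KK$ and the following properties. It has a generically finite morphism to $\overline{\mathcal A}$, and $C$ extends to a stable curve over $B$. Outside a simple normal crossings divisor $D$, both families are smooth and proper and $f$ is defined. The homomorphism $\operatorname{Jac}(C)\to A$ extends to the semiabelian schemes over $B$, because homomorphisms of semiabelian schemes over a normal base extend from a dense open set~\cite[Proposition I.2.7]{FC}.

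The center of $\nu$ on $B$ is a closed point $b$. Choose parameters $y_1,\dots,y_d$ at $b$ such that $D$ lies in $\{\prod y_l=0\}$ near $b$. Let $\Ga$ be the dual graph of the fiber over $b$, so that $b_1(\Ga)\leq h$. The node corresponding to an edge $e$ has a local equation $xx'=\prod_ly_l^{n_{el}}$. We set
\[
\ell(e)=\sum_ln_{el}\,\nu(y_l)>0.
\]

Let $C'$ and $A'$ be the smooth fibers over a point near $b$. For an oriented edge $e$, let $\delta_e\in H_1(C',\ZZ)$ be its vanishing cycle. We orient it so that $\langle\alpha,\delta_e\rangle$ is the coefficient of $e$ in the image of $\alpha$ under the surjection $H_1(C',\ZZ)\to H_1(\Ga,\ZZ)$. By the Picard--Lefschetz formula, the logarithm of the monodromy around $y_l=0$ is
\[
N_l(\alpha)=\sum_en_{el}\langle\alpha,\delta_e\rangle\delta_e.
\]
Let $N'_l$ be the corresponding operator on $H_1(A',\ZZ)$, so that $f_*N_l=N'_lf_*$. Each $t_k$ pulls back to a unit times a monomial in the $y_l$. Hence $\sum_l\nu(y_l)N'_l$ is the operator with matrix $Q$.

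The image of $\sum_lN_l$ spans the same rational subspace as the $\delta_e$. So $\ga(e)=f_*\delta_e$ lies in the span of the $a_i$, which we identify with $\ZZ^g$. The vanishing cycles around a component of the fiber bound a subsurface of $C'$, and this gives the balancing condition. Weighting the identities $f_*N_l=N'_lf_*$ by $\nu(y_l)$, we get
\begin{equation}\label{eq:PL}
\sum_e\ell(e)\langle\alpha,\delta_e\rangle\ga(e)=Q\la,\qquad\text{where }\la^i=\langle f_*\alpha,a_i\rangle.
\end{equation}
Thus $\Ga$ is a tropical curve over $Q$.

Let $f^!:H_1(A',\ZZ)\to H_1(C',\ZZ)$ be the adjoint of $f_*$. The equation $f_*[C]=m\theta^{g-1}/(g-1)!$ is equivalent to $f_*f^!=m\cdot\mathrm{Id}$. Taking $\alpha=f^!b_i$ in~\eqref{eq:PL} for each $i$ gives $E_\Ga=mQ$. So $\Ga$ has degree $m$.

It remains to count sites. Let $Z\subseteq B$ be the closure of the center of $\nu_r$. It contains $b$, and $y_l$ vanishes on $Z$ exactly when $\nu(y_l)\notin F_{r+1}$. We may compute $s_r(C,\nu)$ at a general point $b'\in Z$ near $b$. The nodes that persist over $b'$ are those with $\ell(e)\notin F_{r+1}$. Hence the components of the fiber over $b'$ correspond to the clusters of level $r$.

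The vanishing cycles of $A'$ at $b'$ span the sum $V_r$ of the images of those $N'_l$ for which $y_l$ vanishes on $Z$. The matrices of these operators are positive semidefinite, and $Q$ is a positive combination of them modulo $F_{r+1}$. By~\eqref{eq:positive}, it follows that $V_r$ is spanned by $a_1,\dots,a_r$. The rational first homology of the abelian part over $b'$ is $V_r^\perp/V_r$.

Let $P$ be a cluster of level $r$, and let $\Sigma_P\subseteq C'$ be the corresponding subsurface. The homomorphism from the Jacobian of the component to the abelian part acts on homology by the map $H_1(\Sigma_P,\QQ)\to V_r^\perp/V_r$ induced by $f_*$. If $P$ contains a heavy edge $e$, then $\delta_e$ lies in $\Sigma_P$ and $f_*\delta_e=\ga(e)\notin V_r$. So each site of level $r$ is counted by $s_r(C,\nu)$.
\end{proof}

\section{Proofs of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
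Suppose that $s_r(C,\nu)<(N+1)^k$. The tropical curve $\Ga$ of Proposition~\ref{prop:trop} has fewer than $(N+1)^k$ sites of level $r$, and hence also of level $kL\leq r$. It has degree $m$ and genus at most $h$, so Theorem~\ref{thm:tropical} gives the result.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
We apply Theorem~\ref{thm:main} with $r=g-1$. For (1), take $k=1$, $L=g-1$ and $N=s$.

In the other parts $L$ tends to infinity, and we take $N=\lfloor L/\log L\rfloor$. Then $L\geq4N-3$ for large $L$, and
\[
\log(L-4N+3)!=(1+o(1))L\log L,\qquad\log(N+1)=(1+o(1))\log L.
\]
For (2), take $k=\lfloor c\rfloor+1$ and $L=\lfloor(g-1)/k\rfloor$. Since $k>c$, we have $(N+1)^k>g^c\geq s$ for large $g$. So the second alternative of the theorem holds.

For (3), fix $c'>c$, and take $L=\lceil c'g/\log g\rceil$ and $k=\lfloor(g-1)/L\rfloor$. Then $\log(L-4N+3)!=(c'+o(1))g$, so the second alternative fails for large $g$. Hence $\log s\geq(1/c'-o(1))(\log g)^2$, and we let $c'$ tend to $c$.

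For (4), choose a flag cusp by Lemma~\ref{lem:exist}, and take $k=L=\lfloor\sqrt{g-1}\rfloor$. Both $(N+1)^k$ and $(L-4N+3)!$ equal $g^{(1/2+o(1))\sqrt g}$. Since $h\geq s$, either alternative gives the claim.
\end{proof}

\begin{example}
For $g=3$ and $g=4$, the bound $m\geq(g-2)!$ of Corollary~\ref{cor:main}(1) equals the degree of an Abel--Jacobi curve and of an Abel--Prym curve, respectively. For $g=5$, an Abel--Prym curve has degree $2<3!$. For $g=6$, the curves of~\cite{ADFIO} have degree $6<4!$. So in these last two cases, the curve has $s_{g-1}(C,\nu)\geq2$ at every flag cusp $\nu$.
\end{example}

\end{document}
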